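\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Sph}{\mathcal S}
\newcommand{\Sq}{\mathsf S}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The rate of approach to the conformal dimension]{The conformal dimension of the Brownian sphere is approached at rate $H^{-25/12}(\log H)^{-3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Miller and Tian proved that quasisymmetric mappings can bring the Hausdorff dimension of the Brownian sphere arbitrarily close to $2$. We determine how close it can be brought with a given amount of distortion. Over mappings of distortion at most $H$, the infimum of the dimension exceeds $2$ by a quantity comparable to $H^{-25/12}(\log 2H)^{-3/2}$. The same holds for the $\gamma$-Liouville quantum gravity sphere for every $\gamma\in(0,2)$, with $25/12$ replaced by $Q^2/2$, where $Q=2/\gamma+\gamma/2$. The lower bound applies to every metrically $H$-quasiconformal mapping of an open subset, and the rate is a quasisymmetric invariant.
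\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{Brownian sphere} is the random metric space obtained by Le Gall \cite{LG} and Miermont \cite{Mie} as the scaling limit of uniform planar quadrangulations. It is a topological two-sphere of Hausdorff dimension $4$. By the work of Miller and Sheffield \cite{MS}, it is the case $\gamma=\sqrt{8/3}$ of the \emph{$\gamma$-Liouville quantum gravity (LQG) sphere}, whose metric was constructed for all $\gamma\in(0,2)$ in \cite{DDDF,GM}. This paper concerns the amount by which these spaces must be distorted in order to lower their dimension.

Let $f\colon(X,D)\to(Y,d)$ be a homeomorphism of metric spaces. For $\lambda>0$, put
\[
H_\lambda(f)=\sup\left\{\frac{d(f(x),f(z))}{d(f(x),f(y))}: x\ne y,\ D(x,z)\le\lambda D(x,y)\right\}.
\]
The mapping $f$ is \emph{quasisymmetric} if $H_\lambda(f)\le\eta(\lambda)$ for some homeomorphism $\eta$ of $[0,\infty)$ and all $\lambda>0$. We call $H_1(f)$ the \emph{distortion} of $f$; it is the usual constant of weak quasisymmetry \cite{Hei}. Writing $\dim$ for Hausdorff dimension, define
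\[
\Delta_X(H)=\inf\{\dim f(X): f\text{ is quasisymmetric and }H_1(f)\le H\},\qquad H\ge1.
\]
As $H\to\infty$, this function decreases to Pansu's \emph{conformal dimension} of $X$ \cite{Pan}.

Miller and Tian \cite{MT} proved that the limit is $2$ for the Brownian sphere, and conjectured the same for all $\gamma\in(0,2)$. Their theorem gives no rate of convergence and does not say whether the limit is attained. We determine $\Delta_X(H)-2$ up to a constant factor, for all $H$ and all $\gamma$. Let
\[
Q=\frac2\gamma+\frac\gamma2,\qquad \Psi(H)=H^{-Q^2/2}(\log 2H)^{-3/2}.
\]

\begin{theorem}\label{thm:main}
Let $\gamma\in(0,2)$ and let $\Sph$ be a $\gamma$-LQG sphere. There are deterministic constants $c,C>0$, depending only on $\gamma$, such that almost surely
\[
2+c\,\Psi(H)\le\Delta_\Sph(H)\le2+C\,\Psi(H),\qquad\forall H\ge1.
\]
In particular, the Brownian sphere satisfies $\Delta_\Sph(H)-2\asymp H^{-25/12}(\log 2H)^{-3/2}$.
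\end{theorem}

Letting $H\to\infty$ recovers the theorem of \cite{MT} and gives the statement conjectured there. The lower bound shows that the conformal dimension is not attained. The exponent does not involve the Hausdorff dimension of $\Sph$. In terms of the central charge $\mathbf c=25-6Q^2$, it equals $(25-\mathbf c)/12$.

The lower bound needs only an infinitesimal hypothesis on a small piece of the sphere. A homeomorphism $f$ is \emph{metrically $H$-quasiconformal} if, for every $x$,
\[
\limsup_{r\to0}\frac{\sup\{d(f(x),f(z)):D(x,z)\le r\}}{\inf\{d(f(x),f(y)):D(x,y)\ge r\}}\le H.
\]

\begin{theorem}\label{thm:qc}
There is $c=c(\gamma)>0$ such that the following holds almost surely. If $H\ge1$ and $f$ is a metrically $H$-quasiconformal homeomorphism from a nonempty open set $U\subset\Sph$ onto any metric space, then $\dim f(U)\ge2+c\,\Psi(H)$.
\end{theorem}

The distortion is not submultiplicative under composition, so the decay of $\Delta_X$ is not automatically a quasisymmetric invariant. For LQG spheres it is.

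\begin{theorem}\label{thm:inv}
Almost surely, every metric space $Y$ which is quasisymmetrically equivalent to $\Sph$ satisfies $\Delta_Y(H)-2\asymp\Psi(H)$ as $H\to\infty$, with constants depending on $Y$. In particular,
\[
\frac{Q^2}2=-\lim_{H\to\infty}\frac{\log(\Delta_Y(H)-2)}{\log H}.
\]
\end{theorem}

Thus the conformal dimension does not depend on $\gamma$, but the rate at which it is approached determines $\gamma$.

Sharp relations between distortion and dimension are classical for quasiconformal mappings of the plane, by Astala's theorem \cite{Ast}. For random spaces, the results closest to ours, besides \cite{MT}, are the following.
\begin{itemize}
\item The Brownian sphere has no quasisymmetric embedding in a doubling space \cite{Tro}, and LQG metrics are not doubling \cite{Hug}.
\item The Brownian sphere has no nontrivial quasisymmetric automorphism, and two independent copies are not quasisymmetrically equivalent \cite{MTrigid}.
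\item The Brownian tree has conformal dimension one \cite{MTtree}.
\item No quasisymmetric mapping lowers the dimension of the graph of Brownian motion \cite{BHL}.
\end{itemize}
We do not treat the critical value $\gamma=2$, and we do not determine whether $(\Delta_\Sph(H)-2)/\Psi(H)$ has a limit.

\subsection{Outline of the proof}

As in \cite{MT}, we compare the random metric with the Euclidean metric of its conformal embedding. The obstruction to making the two comparable with distortion $H\approx2^\ell$ is a \emph{bottleneck}: a Euclidean disk of radius $2^{-j}$ whose LQG diameter is at least its LQG distance to the concentric circle of radius $2^{\ell-j}$. Logarithms of LQG distances at successive scales around a point behave like a Gaussian random walk with drift $-Q\log2$. A bottleneck asks this walk to be near its running maximum after $\ell$ steps, which has probability of order
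\[
\psi(\ell)=2^{-Q^2\ell/2}\ell^{-3/2}\asymp\Psi(2^\ell).
\]
Our theorem says that the excess dimension is comparable to this probability.

For the upper bound, \cite{MT} uses weights on a hyperbolic filling, following Carrasco Piaggio \cite{CP}. That construction loses a constant factor in each generation, whereas we can afford to lose one only at a bottleneck. We therefore start from the round metric and enlarge it only where the distortion inequality forces us to. This gives a metric $\rho$ with the right distortion and dimension. It need not be quasisymmetric to the LQG metric $D$, but we show that $(\rho D^\theta)^\beta$, with $\beta$ near $1$ and $\theta$ near $0$, is comparable to a metric which is.

For the lower bound, we follow the length--area method underlying \cite{Pan}. Along a horizontal line, the difference quotients of any metric over dyadic segments form a submartingale. If the distortion is at most $H$, this submartingale must grow by a definite factor across each bottleneck. We turn this into multiplicative weights whose $L^2$ norms decay exponentially, at a rate of order $\psi(\ell)$ per scale, and test them against an arbitrary cover. The principle that a defect recurring at all scales forces a dimension gap is familiar from the antenna set of Bishop and Tyson \cite{BT}.

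Section~\ref{sec:background} lists the facts about LQG that we use. Section~\ref{sec:estimates} estimates the frequency of bottlenecks. Section~\ref{sec:upper} constructs the metrics for the upper bound, and Section~\ref{sec:lower} constructs the weights for the lower bound. The three theorems are deduced in Section~\ref{sec:proof}.

\section{Background on Liouville quantum gravity}\label{sec:background}

\subsection{Notation and conventions}

We fix $\gamma\in(0,2)$, and all constants may depend on it. The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds up to constant factors. The open Euclidean disk is $B_r(x)$. The diameter of $E$ in a metric $d$ is $\diam(E;d)$, and $\diam E$ is its Euclidean diameter. For a length metric $D$ and an open set $U$, the internal metric $D(\cdot,\cdot;U)$ is the infimum of the lengths of paths in $U$.

\subsection{The LQG metric}

Let $h$ be a whole-plane Gaussian free field (GFF), with circle averages $h_r(x)$, normalized by $h_1(0)=0$. Its LQG metric $D_h$ is a length metric on $\C$ which induces the Euclidean topology. Its Hausdorff dimension is a finite constant $d_\gamma>2$ \cite{GP}. Put $\xi=\gamma/d_\gamma$. The metric has the following properties \cite{GM}.
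\begin{itemize}
\item \emph{Locality.} $D_h(\cdot,\cdot;U)$ is determined by $h|_U$.
\item \emph{Weyl scaling.} Almost surely, for every continuous $\varphi$, the $D_{h+\varphi}$-length of a path is the integral of $e^{\xi\varphi}$ against its $D_h$-length.
\item \emph{Coordinate change.} $D_h(r\cdot+x,r\cdot+x)=D_{h(r\cdot+x)+Q\log r}$ for $r>0$ and $x\in\C$.
\end{itemize}
The law of $h$ modulo additive constants is invariant under translations and dilations. Hence so is the law of $D_h$ modulo multiplicative constants. We need two moment bounds.

\begin{lemma}[{\cite[Propositions 3.1 and 3.9]{DFGPS}}]\label{lem:moments}
Let $U$ be a connected open set, and let $K_1,K_2\subset U$ be disjoint compact connected sets, each with more than one point. Then $D_h(K_1,K_2;U)$ has finite moments of all real orders, and $\sup_{u,v\in K_1}D_h(u,v;U)$ has finite moments of all orders less than $4d_\gamma/\gamma^2=4/(\gamma\xi)$.
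\end{lemma}

\subsection{The LQG sphere}

The field $\Phi$ of the $\gamma$-LQG sphere \cite{DMS} is obtained from $h$ by replacing the radial part $h_{|\cdot|}(0)$ with another continuous radial process, built from a Bessel excursion. The metric $D=D_\Phi$ extends to the two marked points $0,\infty$, and $\Sph=(\Ch,D)$ is a compact geodesic space with the usual topology of the Riemann sphere. The law of $\Phi$ is an infinite measure. All our statements are unchanged when $D$ is multiplied by a constant, so they pass from this measure to the sphere of unit area.

\begin{lemma}\label{lem:compare}
Almost surely, each point of $\C\setminus\{0\}$ has a neighborhood $U$ such that $bD_h\le D\le2bD_h$ on $U\times U$ for some $b>0$.
\end{lemma}

\begin{proof}
The function $\Phi-h$ is continuous on $\C\setminus\{0\}$. Choose a neighborhood $U'$ on which $e^{\xi(\Phi-h)}$ takes values in some interval $[b,2b]$. If $U\subset U'$ is small enough, nearly minimizing paths between points of $U$, for either metric, stay in $U'$. Now apply Weyl scaling.
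\end{proof}

\section{Estimates for bottlenecks}\label{sec:estimates}

This section concerns $D_h$ only. We reduce distances near a point to a random walk, and then bound the frequency of bottlenecks from above (Proposition~\ref{prop:few}) and from below (Proposition~\ref{prop:many}).

\subsection{Distances in concentric annuli}

Fix $x\in\C$. For integers $i<j$, let $\F[i,j]$ be the $\sigma$-algebra generated by $h$ on $\{2^{-j}<|z-x|<2^{-i}\}$, viewed modulo additive constants. For $k\in\Z$, put
\[
A_k=\{2^{-k-1}\le|z-x|\le2^{-k}\},\qquad Y_k=h_{2^{-k}}(x)-Qk\log2.
\]
The increments of $Y$ are independent Gaussian variables with mean $-Q\log2$ and variance $\log 2$. Let $m_k$ be the $D_h$-distance between the two boundary circles of $A_k$. Let $M_k$ be the diameter of $A_k$ for the internal metric of $\{2^{-k-2}<|z-x|<2^{-k+1}\}$.

\begin{lemma}\label{lem:radial}
There is a stationary sequence $R_k\ge1$, independent of the increments of $Y$ and with law not depending on $x$, such that $R_k$ is $\F[k-1,k+2]$-measurable, $\E R_0^s<\infty$ for $s<4/(\gamma\xi)$, and
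\[
M_k\le R_k\exp\Big(\xi\max_{k-1\le j\le k+2}Y_j\Big),\qquad m_k\ge R_k^{-1}\exp\big(\xi(Y_k\wedge Y_{k+1})\big).
\]
\end{lemma}

\begin{proof}
Let $\varphi(z)$ be the piecewise linear interpolation of $(Y_k)$ at time $-\log_2|z-x|$. Then $h-\varphi=g-Q\log|\cdot-x|$, where $g$ is the sum of the non-radial part of $h$ and a concatenation of independent Brownian bridges in the radial variable. The field $g$ is independent of the increments of $Y$, is unchanged when a constant is added to $h$, and is invariant in law under dilation by $2$ about $x$.

Define $M_k^*,m_k^*$ like $M_k,m_k$, using $h-\varphi$ in place of $h$, and put $R_k=1\vee M_k^*\vee(1/m_k^*)$. Coordinate change gives stationarity, locality gives measurability, and Weyl scaling gives the two inequalities. For the moments, take $x=0$ and $k=0$. Then $R_0\le(1\vee M_0\vee m_0^{-1})\exp(\xi\max_{-1\le j\le2}|Y_j|)$, and we apply Lemma~\ref{lem:moments} and H\"older's inequality.
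\end{proof}

The next lemma is a form of Gaussian hypercontractivity. It carries no multiplicative constant, which makes it suitable for rare events.

\begin{lemma}\label{lem:decouple}
For each $r>1$ there is an integer $L_r\ge1$ with the following property. If $F_k\ge0$ is $\F[i_k,j_k]$-measurable for $1\le k\le n$, and $i_{k+1}\ge j_k+L_r$ for $k<n$, then
\[
\E\prod_kF_k\le\prod_k(\E F_k^r)^{1/r}.
\]
\end{lemma}

\begin{proof}
Write $z=x+e^{-t+i\theta}$ and expand $h$ in a Fourier series in $\theta$. The coefficients are independent processes in $t$. The constant coefficient is a Brownian motion, and those of $\cos m\theta$ and $\sin m\theta$ are Ornstein--Uhlenbeck processes with covariance $m^{-1}e^{-m|t-t'|}$. Let $Z_k$ be a linear functional of $h$, modulo constants, on the $k$th annulus. Brownian increments over disjoint intervals are independent. The Markov property of the other coefficients therefore bounds the absolute correlation of $Z_k$ and $Z_{k'}$ by $2^{-L_r|k-k'|}$. For $L_r$ large, it follows that
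\[
\operatorname{Var}\sum_kZ_k\le r\sum_k\operatorname{Var}Z_k.
\]
By \cite[Theorem 1(i)]{CDP}, this condition on all linear functionals of finitely many jointly Gaussian vectors implies the asserted inequality for nonnegative functions of those vectors. Martingale convergence extends it to bounded $F_k$, and monotone convergence to all $F_k$.
\end{proof}

\begin{lemma}\label{lem:merge}
Almost surely, for every $\zeta>0$ there is $C<\infty$ with the following property. Let $\delta=2^{-n}$ with $n\ge0$, and let $v\in\delta\Z^2\cap[0,1]^2$. If $E_1,\dots,E_N$ are bounded sets which meet $B_\delta(v)$ and have Euclidean diameter greater than $4\delta$, then
\[
\diam\Big(\bigcup_iE_i;D_h\Big)\le C\delta^{-\zeta}\max_i\diam(E_i;D_h).
\]
\end{lemma}

\begin{proof}
In the annulus $\{\delta<|z-v|<2\delta\}$, consider the infimal $D_h$-length of a loop separating the boundary circles, divided by the distance between these circles. The law of this ratio does not depend on $(\delta,v)$. Such a loop can be assembled from lengthwise crossings of four rectangles, so the ratio has all positive moments by Lemma~\ref{lem:moments}. By the Borel--Cantelli lemma it is at most $C\delta^{-\zeta}$ for all $(\delta,v)$.

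Let $t=\max_i\diam(E_i;D_h)$. Each $E_i$ has points on both sides of the annulus. Hence the distance across is at most $t$, and each $E_i$ is at distance at most $t$ from every separating loop. The union therefore has diameter at most $(4+C\delta^{-\zeta})t$.
\end{proof}

\subsection{Random walk estimates}

\begin{lemma}\label{lem:walk}
\textup{(i)} For each $a>Q$, uniformly in $n\ge1$,
\[
\E\exp\Big(aY_n-a\max_{0\le k<n}(Y_k\wedge Y_{k+1})\Big)\lesssim\psi(n).
\]
\textup{(ii)} There is $K_1<\infty$ such that, uniformly in $n\ge2$,
\[
\P\Big[Y_n=\max_{0\le k\le n}Y_k,\quad Y_{n-1}\ge Y_n-1,\quad\sum_{k=0}^ne^{\xi(Y_k-Y_n)}\le K_1\Big]\gtrsim\psi(n).
\]
\end{lemma}

\begin{proof}
Let $S$ be a centered Gaussian walk with step variance $\log2$ and $S_0=0$. The law of $(Y_k-Y_0)_{0\le k\le n}$ has density $2^{-Q^2n/2}e^{-QS_n}$ with respect to that of $S$. The ballot estimate \cite[Lemma 2.2]{AS} states that, for $u,v\ge0$,
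\[
\P\Big[u+\min_{k\le n}S_k\ge0,\ u+S_n\in[v,v+1]\Big]\lesssim(1+u)(1+v)n^{-3/2}.
\]
Summing over $v$ gives, for fixed $b>0$ and all $n\ge0$,
\begin{equation}\label{eq:ballot}
\E\Big[e^{-b(u+S_n)};\ u+\min_{k\le n}S_k\ge0\Big]\lesssim(1+u)(n+1)^{-3/2}.
\end{equation}
We also use $\sum_{k=0}^n(k+1)^{-3/2}(n-k+1)^{-3/2}\lesssim n^{-3/2}$.

(i) Change measure, and decompose according to the index $k$ at which $S$ is maximal on $\{0,\dots,n-1\}$. Apart from the factor $2^{-Q^2n/2}$, the integrand is at most
\[
e^{-QS_k}\cdot e^{a|S_{k+1}-S_k|}e^{(a-Q)(S_n-S_k)}.
\]
By time reversal and \eqref{eq:ballot}, the steps up to time $k$ contribute $\lesssim(k+1)^{-3/2}$. For the later steps, condition on the first, integrate out the last, and apply \eqref{eq:ballot} to the negatives of the steps in between. They contribute $\lesssim(n-k+1)^{-3/2}$; when $n-k\le2$ this is immediate. Summing over $k$ proves (i).

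(ii) Let $G=\{\min_{k\le n}S_k\ge0,\ S_1\le1,\ S_n\le2\}$. By time reversal and the change of measure, it suffices to prove
\[
\P\Big[G,\ \sum_{k=0}^ne^{-\xi S_k}\le K_1\Big]\gtrsim n^{-3/2}.
\]
A finite sequence with nonnegative sum has a cyclic shift whose partial sums are all nonnegative. Hence
\[
\P[G]\ge\P[0\le S_1\le1]\,\frac{\P[0\le S_{n-1}\le1]}{n-1}\gtrsim n^{-3/2}.
\]
Applying \eqref{eq:ballot} after time $k$ and then before it gives $\E[e^{-\xi S_k};G]\lesssim(k+1)^{-3/2}(n-k+1)^{-3/2}$. Thus $\E[\sum_ke^{-\xi S_k}\mid G]$ is bounded, and Markov's inequality provides $K_1$.
\end{proof}

\subsection{The frequency of bottlenecks}

\begin{definition}\label{def:bottleneck}
A pair of integers $i<j$ is a \emph{$\lambda$-bottleneck at $x$} if there are $u,v,w\in\C$ with
\[
|u-x|\vee|v-x|\le2^{-j},\qquad|w-x|\ge2^{-i},\qquad D_h(u,w)\le\lambda D_h(u,v).
\]
Given integers $\ell_1,\ell_2\ge1$ and numbers $\lambda_1,\lambda_2>0$, put
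\[
\Lambda_n(x)=\max\sum_r(j_r-i_r-\ell_{\sigma_r}).
\]
The maximum is over all, possibly empty, sequences $0\le i_1<j_1\le i_2<j_2\le\dots\le n$ and types $\sigma_r\in\{1,2\}$ such that each $(i_r,j_r)$ is a $\lambda_{\sigma_r}$-bottleneck at $x$.
\end{definition}

\begin{proposition}\label{prop:few}
There are $p_0>2$, $s>0$, $\ell_0\ge1$ and $C_0<\infty$, depending only on $\gamma$, such that whenever $\ell_1,\ell_2\ge\ell_0$,
\[
\E\,2^{p_0\Lambda_n(x)}\le\big(1+C_0\lambda_1^s\psi(\ell_1)+C_0\lambda_2^s\psi(\ell_2)\big)^n,\qquad\forall x\in\C,\ \forall n\ge0.
\]
\end{proposition}

\begin{proof}
The roots of $aQ-a^2/2=2$ are $\gamma$ and $4/\gamma$, and $Q$ lies between them. Fix $a\in(Q,4/\gamma)$ and put $s=a/\xi$. Choose $p_0>2$ and $\varepsilon>0$ with
\begin{equation}\label{eq:slack}
p_0+\varepsilon s<aQ-a^2/2.
\end{equation}
Choose $r_0>1$ with $r_0s<4/(\gamma\xi)$, and put $L=L_{r_0}+3$ and $\ell_0=2L$.

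\emph{Step 1: reduction to separated annuli.} A bottleneck depends on the field at all smaller scales, so we first replace it by a local event. For integers $i,t\ge0$ and a type $\sigma$, define
\[
\mathcal B(i,t,\sigma)=\Big\{M_{i+\ell_\sigma+t}\ge(1-2^{-\varepsilon})\lambda_\sigma^{-1}2^{-\varepsilon t}\max_{i\le l<i+\ell_\sigma-L}m_l\Big\}.
\]
Suppose that $(i,j)$ is a $\lambda_\sigma$-bottleneck and $i\le i'\le j-\ell_\sigma$. Then
\[
\max_{i'\le l<j}m_l\le D_h(u,w)\le\lambda_\sigma D_h(u,v)\le\lambda_\sigma\sum_{k\ge j}M_k.
\]
Comparing with a geometric series, we find $k\ge j$ such that $\mathcal B(i',k-i'-\ell_\sigma,\sigma)$ occurs.

Take a sequence attaining $\Lambda_n(x)$ and examine its terms in order, keeping a pointer $e$ which starts at $0$. For the term $(i,j,\sigma)$, put $i'=i\vee e$. If $j<i'+\ell_\sigma$, do nothing. Otherwise choose $k\ge j$ as above, record the triple $(i',t,\sigma)$ with $t=k-i'-\ell_\sigma$, and move the pointer to $k+L$. In both cases, with $e$ the value of the pointer before this term,
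\[
j-i-\ell_\sigma\le\big|[i,j)\cap[0,e)\big|+(j-i'-\ell_\sigma)_+.
\]
A recorded term contributes $j-i'-\ell_\sigma$ through the second summand. The terms examined while the pointer has the value $k+L$ set by this term contribute at most $k+L-j$ in total through the first summand, since their intervals are disjoint and lie to the right of $j$. These two amounts add up to $t+L$. Consequently
\begin{equation}\label{eq:expand}
2^{p_0\Lambda_n(x)}\le\sum\prod_r2^{p_0(t_r+L)}\one_{\mathcal B(i_r,t_r,\sigma_r)}.
\end{equation}
The sum is over finite sequences of triples with $0\le i_r<n$ and $i_{r+1}\ge k_r+L$, where $k_r=i_r+\ell_{\sigma_r}+t_r$.

\emph{Step 2: the probability of one sequence.} Let $l_r$ be the first maximizer of $Y_l\wedge Y_{l+1}$ over $i_r\le l<i_r+\ell_{\sigma_r}-L$. Lemma~\ref{lem:radial} gives
\[
\one_{\mathcal B(i_r,t_r,\sigma_r)}\lesssim\lambda_{\sigma_r}^s2^{\varepsilon st_r}R_{l_r}^sR_{k_r}^s\,\Xi_r,\qquad
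\Xi_r=\exp\Big(a\max_{k_r-1\le j\le k_r+2}Y_j-a(Y_{l_r}\wedge Y_{l_r+1})\Big).
\]
Condition on the increments of $Y$. This fixes the indices $l_1<k_1<l_2<\cdots$, which are at least $L$ apart, and does not affect the law of $(R_k)$. By Lemma~\ref{lem:decouple}, the factors $R^s$ contribute at most a constant for each $r$.

The variables $\Xi_r$ depend on disjoint sets of increments of $Y$, so they are independent. Split the walk at time $i_r+\ell_{\sigma_r}-L$. Using Lemma~\ref{lem:walk}(i) before this time and Gaussian exponential moments after it, we get
\[
\E\,\Xi_r\lesssim\psi(\ell_{\sigma_r})2^{-(aQ-a^2/2)t_r}.
\]
Insert these bounds in \eqref{eq:expand}. The sums over the $t_r$ converge by \eqref{eq:slack}. Summing over the types, and then over subsets $\{i_r\}$ of $\{0,\dots,n-1\}$, gives the result.
\end{proof}

For the opposite bound we need the probability of seeing a bottleneck among $\ell$ consecutive, overlapping ranges of scales. Using disjoint ranges would lose a factor $\log H$.

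\begin{proposition}\label{prop:many}
For each $\lambda\ge1$ there are $K>1$ and $c>0$ with the following property. For $\ell\ge1$, put
\[
T_j=\sum_{k=j-\ell}^jM_k,\qquad\mathcal E_j(x)=\{\lambda T_j\le m_{j+3},\ T_j\le(K-1)m_{j-1}\}\in\F[j-\ell-1,j+5].
\]
If $\J$ is a subset of $\ell$ consecutive integers, then $\P[\bigcup_{j\in\J}\mathcal E_j(x)]\ge c\,\psi(\ell)\,\#\J$.
\end{proposition}

\begin{proof}
For a constant $K_2>0$ chosen below, let $G_j$ be the event that:
\begin{itemize}
\item the walk $Y$ on $[j-\ell-1,j]$ satisfies the conditions of Lemma~\ref{lem:walk}(ii);
\item $Y_{j+1},Y_{j+2}\le Y_j$ and $Y_{j+4}>Y_{j+3}\ge Y_j+K_2$;
\item $Y_k<Y_{j+4}$ for $j+4<k\le j+\ell+4$.
\end{itemize}
These three conditions are independent. The last has probability bounded below, because the drift is negative. Hence $\P[G_j]\ge c(K_2)\psi(\ell)$. On $G_j$, the unique maximum of $Y$ on $[j-\ell-1,j+\ell+4]$ is at $j+4$. The events $G_j$, $j\in\J$, are therefore disjoint.

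On $G_j$ we have
\[
\sum_{k=j-\ell}^j\exp\Big(\xi\max_{k-1\le i\le k+2}Y_i\Big)\le4(K_1+2)e^{\xi Y_j}.
\]
Also $\E R_0<\infty$, since $4d_\gamma/\gamma^2>1$. By Lemma~\ref{lem:radial} and Markov's inequality there is $K_3\ge1$, independent of $K_2$ and $\ell$, such that with conditional probability at least $1/2$ given $G_j$,
\[
T_j\le K_3e^{\xi Y_j},\qquad m_{j-1}\ge K_3^{-1}e^{\xi(Y_j-1)},\qquad m_{j+3}\ge K_3^{-1}e^{\xi(Y_j+K_2)}.
\]
These inequalities imply $\mathcal E_j(x)$ if we take $K=1+e^\xi K_3^2$ and $e^{\xi K_2}>\lambda K_3^2$. Summing over $j\in\J$ finishes the proof.
\end{proof}

\section{Constructing a metric of small dimension}\label{sec:upper}

The goal of this section is the following form of the upper bound.

\begin{proposition}\label{prop:upper}
For each integer $\lambda\ge2$ there is a constant $C_\lambda$ such that, almost surely, for every $H\ge C_\lambda$ there is a quasisymmetric mapping $f$ of $\Sph$ with $H_\lambda(f)\le H$ and $\dim f(\Sph)\le2+C_\lambda\Psi(H)$.
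\end{proposition}

\subsection{Enlarging the round metric}

Let $d_0$ be the chordal metric on $\Ch$, scaled to have diameter one. For $u\ne v$, put
\[
\mu_{u,v}(x,y)=\frac{d_0(x,y)}{d_0(x,y)+\omega(x)+\omega(y)},\qquad\text{where }\omega(x)=d_0(x,u)+\tfrac12d_0(u,v).
\]
This is a Steinhaus transform of $d_0$, and it is a metric. Indeed, with $a=d_0(x,y)$ and $b=d_0(y,z)$, the fact that $\omega$ is $1$-Lipschitz gives
\[
\mu_{u,v}(x,z)\le\frac{a+b}{a+b+\omega(x)+\omega(z)}\le\frac a{a+\omega(x)+\omega(y)}+\frac b{b+\omega(y)+\omega(z)}.
\]
It satisfies $\mu_{u,v}\le1$ and $\mu_{u,v}(u,v)=1/3$.

Fix parameters $(\ell_1,\lambda_1)$ and $(\ell_2,\lambda_2)$. Let $\mathcal T_\sigma$ be the set of triples $(u,v,w)$ in $\Ch$ with $u\ne v$ and $D(u,w)\le\lambda_\sigma D(u,v)$. We define a metric $\rho$ satisfying
\begin{equation}\label{eq:fixed}
\rho(x,y)=d_0(x,y)\vee\sup_{\sigma\in\{1,2\}}\ \sup_{(u,v,w)\in\mathcal T_\sigma}2^{-\ell_\sigma-7}\rho(u,w)\,\mu_{u,v}(x,y)
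\end{equation}
by iterating the right-hand side, starting from $d_0$. The iterates are an increasing sequence of metrics bounded by one. Their limit $\rho$ is a metric and solves \eqref{eq:fixed}. Taking $(x,y)=(u,v)$ shows that
\begin{equation}\label{eq:weak}
D(u,w)\le\lambda_\sigma D(u,v)\quad\Longrightarrow\quad\rho(u,w)\le2^{\ell_\sigma+9}\rho(u,v).
\end{equation}

For $n\ge0$, let $2^{-n}V_n(x)$ be the $\rho$-diameter of $\{y:d_0(x,y)\le2^{-n}\}$. The next lemma shows that $V_n(x)$ can grow only across a bottleneck.

\begin{lemma}\label{lem:recursion}
If $V_n(x)>4$, there are a type $\sigma$, integers $0\le i<j\le n$ with $j-i-3>\ell_\sigma$, and a triple $(u,v,w)\in\mathcal T_\sigma$ such that $V_n(x)\le2^{j-i-3-\ell_\sigma}V_i(x)$ and
\begin{equation}\label{eq:triple}
d_0(x,u)\vee d_0(x,v)\le2^{-j},\qquad d_0(x,w)>2^{-i-1}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $y$ with $d_0(x,y)=2^{-n}$. If $i\le n$ and $d_0(x,x')\le2^{-i}$, then for all $u\neq v$,
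\[
\mu_{u,v}(x,x')\le\frac{2^{-i}}{2^{-n}+\omega(x)}\le2^{n-i+1}\mu_{u,v}(x,y).
\]
The inequality between the outer terms also holds for $d_0$, and hence for $\rho$ by \eqref{eq:fixed}. Therefore
\begin{equation}\label{eq:growth}
V_i(x)\le2^{n+2}\rho(x,y),\qquad0\le i\le n.
\end{equation}
Since $V_n(x)>4$, we have $\rho(x,y)>d_0(x,y)$. So there are $\sigma$ and $(u,v,w)\in\mathcal T_\sigma$ with
\[
\rho(x,y)<2^{-\ell_\sigma-6}\rho(u,w)\mu_{u,v}(x,y).
\]
Let $j\in[0,n]$ be the largest integer with $d_0(x,u)\vee d_0(x,v)\le2^{-j}$, and let $i\in[0,j]$ be the largest integer with $d_0(x,w)\le2^{-i}$. The denominator of $\mu_{u,v}(x,y)$ is at least $2^{-n}\vee d_0(x,u)\vee d_0(x,v)\ge2^{-j-1}$. Moreover $\rho(u,w)\le2^{-i}V_i(x)$. Hence
\[
2^{n+2}\rho(x,y)<2^{j-i-3-\ell_\sigma}V_i(x).
\]
By \eqref{eq:growth}, the left-hand side is at least $V_n(x)\vee V_i(x)$. This gives the bound on $V_n(x)$, and also $j-i-3>\ell_\sigma$. In particular $i<j$, so $d_0(x,w)>2^{-i-1}$.
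\end{proof}

\begin{lemma}\label{lem:dimrho}
In the notation of Proposition~\ref{prop:few}, let $\ell_1,\ell_2\ge\ell_0$ and $\vartheta=C_0\sum_\sigma(2\lambda_\sigma)^s\psi(\ell_\sigma)$. If $p=2+2\vartheta$ is at most $p_0$, then $\dim(\Ch,\rho)\le p$ almost surely.
\end{lemma}

\begin{proof}
Define $\Lambda_N$ with the parameters $(\ell_\sigma,2\lambda_\sigma)$. Since $2^{2-p}(1+\vartheta)<1$, Proposition~\ref{prop:few} shows that, almost surely, for every bounded set $B$,
\begin{equation}\label{eq:sum}
\sum_{N\ge0}\ \sum_{x\in2^{-N}\Z^2\cap B}2^{-pN}2^{p\Lambda_N(x)}<\infty.
\end{equation}

Around a given point of $\C\setminus\{0\}$, take a disk $U$ as in Lemma~\ref{lem:compare}. Shrink it so that, for some integer $q$,
\[
2^{q-1}|y-z|\le d_0(y,z)\le2^{q+1}|y-z|,\qquad\forall y,z\in U.
\]
Let $U'$ be the concentric disk of half the radius. Choose an integer $n_0\ge|q|$ so large that, for $x\in U'$, the closed $d_0$-ball of radius $2^{-n_0}$ and the closed Euclidean disk of radius $2^{-n_0-q}$ about $x$ lie in $U$.

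Suppose that $x\in U'$, $i\ge n_0$, $j>i+3$, and that $(u,v,w)\in\mathcal T_\sigma$ satisfies \eqref{eq:triple}. Then $|u-x|\vee|v-x|\le2^{-j-q+1}$. A $D$-geodesic from $u$ to $w$ passes through a point $w'\in U$ with $|w'-x|=2^{-i-q-2}$. Since $D(u,w')\le\lambda_\sigma D(u,v)$, Lemma~\ref{lem:compare} shows that $(i+q+2,j+q-1)$ is a $2\lambda_\sigma$-bottleneck at $x$. Its length is $j-i-3$.

Iterate Lemma~\ref{lem:recursion} until reaching an index with $V_i(x)\le4$. This bounds $\log_2V_n(x)$ by $2+\sum(j-i-3-\ell_\sigma)$, summed over disjoint intervals $[i,j)\subset[0,n)$. Replace each $i$ by $i\vee n_0$, which preserves \eqref{eq:triple}, and discard the terms which are no longer positive. The sum decreases by at most $n_0$. We conclude that for $n\ge n_0$,
\[
V_n(x)\le2^{n_0+2}\,2^{\Lambda_N(x)},\qquad x\in U',\quad N=n+q+1.
\]
Thus $\diam(B_{2^{-N}}(x);\rho)\lesssim2^{-N}2^{\Lambda_N(x)}$. For large $N$, these disks with $x\in2^{-N}\Z^2\cap U'$ cover a fixed neighborhood of the given point. By \eqref{eq:sum}, that neighborhood has $\rho$-dimension at most $p$. Countably many such neighborhoods cover $\Ch\setminus\{0,\infty\}$.
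\end{proof}

\subsection{From bounded distortion to quasisymmetry}

Inequality \eqref{eq:weak} does not say that small ratios of distances remain small. The following deterministic lemma repairs this. It is a variant of Frink's chain construction \cite{Fri}. What matters is that the comparison constant depends on neither $\tau$ nor $\beta$.

\begin{lemma}\label{lem:chain}
Let $D,\rho$ be metrics on a set, let $A\ge1$, and let $\tau,\beta\in(0,1)$. Suppose that $\rho(x,z)\le A\rho(x,y)$ whenever $D(x,z)\le\tau D(x,y)$. Then there are $\theta\in(0,1)$ and a metric $d$ such that
\[
(4A+2)^{-1}(\rho D^\theta)^\beta\le d\le(\rho D^\theta)^\beta.
\]
\end{lemma}

\begin{proof}
Put $A_1=4A+2$. Choose an integer $k$ with $A_1k^{1-1/\beta}\le1$, and let $N=2k+1$. Choose $\theta$ with $((\tau/N)^N/N)^\theta\ge1/2$, and put $\pi=\rho D^\theta$. We first show that
\begin{equation}\label{eq:short}
\pi(x_0,x_n)\le A_1\sum_{i=1}^n\pi(x_{i-1},x_i)\qquad\text{whenever }n\le N.
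\end{equation}
Assume $x_0\ne x_n$ and put $r_m=(\tau/N)^mD(x_0,x_n)/N$. One of the $N+1$ intervals $[r_{m+1},r_m)$, $0\le m\le N$, contains none of the numbers $D(x_{i-1},x_i)$. For this $m$, call a step \emph{long} if its $D$-length is at least $r_m$, and \emph{short} otherwise. At least one step is long.

The endpoints of a maximal run of short steps are at $D$-distance at most $Nr_{m+1}=\tau r_m$. One of them is an endpoint of a long step, so their $\rho$-distance is at most $A$ times the $\rho$-length of that step. Each long step is adjacent to at most two runs. Hence $\rho(x_0,x_n)$ is at most $2A+1$ times the total $\rho$-length of the long steps. Each long step has $D(x_{i-1},x_i)^\theta\ge D(x_0,x_n)^\theta/2$, and \eqref{eq:short} follows.

Next we prove by induction on $n$ that every chain satisfies
\begin{equation}\label{eq:long}
\pi(x_0,x_n)\le A_1\Big(\sum_{i=1}^n\pi(x_{i-1},x_i)^\beta\Big)^{1/\beta}.
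\end{equation}
Call $\pi(x_{i-1},x_i)^\beta$ the mass of the $i$th step. By homogeneity, assume the total mass is one. For each $j=1,\dots,k$, select the first step at which the accumulated mass reaches $j/k$. The other steps form at most $k+1$ runs, each of mass at most $1/k$. By induction, the endpoints of a run of mass $t$ are at $\pi$-distance at most $A_1t^{1/\beta}\le t$. A selected step of mass $t$ has $\pi$-length $t^{1/\beta}\le t$. Replace each run by one step and apply \eqref{eq:short}. This gives $\pi(x_0,x_n)\le A_1$, proving \eqref{eq:long}.

Finally, let $d(x,y)$ be the infimum of the total mass of chains from $x$ to $y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $\ell$ be a large integer, and choose $\tau\in(0,1)$ with $\tau^s\le\psi(\ell)$. Construct $\rho$ with
\[
(\ell_1,\lambda_1)=(\ell,\lambda),\qquad(\ell_2,\lambda_2)=(\ell_0,\tau).
\]
By Lemma~\ref{lem:dimrho}, $\dim(\Ch,\rho)\le2+C\psi(\ell)$ almost surely. Here $C$ and the required size of $\ell$ depend only on $\gamma$ and $\lambda$.

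By \eqref{eq:weak} with $\sigma=2$, we may apply Lemma~\ref{lem:chain} with $A=2^{\ell_0+9}$ and $\beta=1/(1+\psi(\ell))$. As $D$ is bounded, the resulting metric satisfies $d\lesssim\rho^\beta$. Hence
\[
\dim(\Ch,d)\le(1+\psi(\ell))(2+C\psi(\ell)).
\]
Let $D(x,z)\le tD(x,y)$, where $t\le\lambda^k$ for an integer $k\ge1$. By connectedness, $D(x,\cdot)$ takes all intermediate values. So $k$ applications of \eqref{eq:weak} with $\sigma=1$ give $\rho(x,z)\le2^{(\ell+9)k}\rho(x,y)$, and therefore
\[
d(x,z)\le(4A+2)\,2^{(\ell+9)k}\,t^{\theta\beta}\,d(x,y).
\]
It follows that the identity $f\colon(\Ch,D)\to(\Ch,d)$ is a quasisymmetric homeomorphism, with $H_\lambda(f)\le(4A+2)\lambda2^{\ell+9}$. Take the largest $\ell$ for which this is at most $H$. Since $A$ depends only on $\gamma$, we have $\psi(\ell)\asymp\Psi(H)$.
\end{proof}

\section{Constructing weights for the lower bound}\label{sec:lower}

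We now work with $D_h$ on the square $\Sq=[0,1]^2$. Recall the constant $L_2$ from Lemma~\ref{lem:decouple}.

\begin{proposition}\label{prop:square}
For each $\lambda\ge1$ there is $c_*>0$ such that, for every integer $\ell\ge L_2+5$, the following holds almost surely. Let $d$ be a metric on $\Sq$ which induces the Euclidean topology. Suppose that:
\begin{itemize}
\item[(a)] $d(x,z)\le\frac{2^\ell}{28}\,d(x,y)$ whenever $\lambda D_h(x,z)\le D_h(x,y)$;
\item[(b)] for some $C,\alpha>0$, we have $d(x,z)\le Ct^\alpha d(x,y)$ whenever $t\ge1$ and $D_h(x,z)\le tD_h(x,y)$.
\end{itemize}
Then $\dim(\Sq,d)\ge2+c_*\psi(\ell)$.
\end{proposition}

The metric $d$ may depend on $h$ in any way. The weights below depend on $h$ but not on $d$, so one almost sure estimate will serve for all $d$. Fix $\lambda$ and $\ell$, and let $K$ be as in Proposition~\ref{prop:many}.

\subsection{Marked segments}

A \emph{segment of level $j$} is a set $[k2^{-j},(k+1)2^{-j}]\times\{y\}\subset\Sq$ with $k\in\Z$. Let $I_j(z)$ be the segment of level $j$ containing $z$. It is unique unless $\operatorname{Re}z$ is a dyadic rational, and we ignore such $z$ in integrals. For a segment $J$ of level $j\ge\ell$, let $J^+$ be the segment of level $j-\ell$ containing it.

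\begin{definition}
A segment $J$ of level $j\ge\ell$, with left endpoint $a$ and right endpoint $b$, is \emph{marked} if both endpoints $e$ of $J^+$ satisfy
\begin{align}
\lambda D_h(a,e)&\le D_h(a,b),\label{eq:M1}\\
D_h(u,e)&\le KD_h(u,w)\quad\text{whenever }u\in J\text{ and }|u-w|>3\cdot2^{-j}.\label{eq:M2}
\end{align}
\end{definition}

We group the levels into blocks of length $3\ell$. For $n\ge0$, put
\[
\delta_n=2^{-3\ell n},\qquad\J_n=[3\ell n+\ell,3\ell n+2\ell)\cap\Z.
\]
Let $\Omega_n$ be the set of $z$ such that $I_j(z)$ is marked for some $j\in\J_n$, and let $N_n=\sum_{k=0}^{n-1}\one_{\Omega_k}$.

\begin{lemma}\label{lem:marks}
There is $c_*=c_*(\gamma,\lambda)>0$ such that, almost surely,
\[
\int_\Sq(8/9)^{2N_n(z)}\,dz\le\delta_n^{6c_*\psi(\ell)}\qquad\text{for all large }n.
\]
\end{lemma}

\begin{proof}
Call $j$ \emph{suitable} for $z$ if the binary digits of $\operatorname{Re}z$ in positions $j,\dots,j+4$ are $0,1,1,1,1$. This means that $J=I_j(z)$ is the left half of its parent, and that $z$ lies in the last sixteenth of $J$. We claim that $J$ is marked if $j\ge\ell$ is suitable and $\mathcal E_j(z)$ occurs.

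Center the annuli $A_k$ at $z$, and let $A=\bigcup_{k=j-\ell}^jA_k$. Then $\diam(A;D_h)\le T_j$, and $A$ contains $a$ and both endpoints of $J^+$. Every path from $a$ to $b$ crosses $A_{j+3}$. Hence $\lambda D_h(a,e)\le\lambda T_j\le m_{j+3}\le D_h(a,b)$. For $u,w$ as in \eqref{eq:M2}, every path from $u$ to $w$ crosses $A_{j-1}\subset A$. So $D_h(u,A)$ and $m_{j-1}$ are both at most $D_h(u,w)$, and $D_h(u,e)\le D_h(u,A)+T_j\le KD_h(u,w)$. This proves the claim.

Let $\nu_k(z)$ be the number of suitable $j\in\J_k$. The union of the corresponding events $\mathcal E_j(z)$ belongs to $\F[3\ell k-1,3\ell k+2\ell+4]$, and has probability at least $c\psi(\ell)\nu_k(z)$ by Proposition~\ref{prop:many}. Consecutive ranges of scales are separated by $\ell-5\ge L_2$. Lemma~\ref{lem:decouple} with $r=2$ gives
\[
\E\,(8/9)^{2N_n(z)}\le\prod_{k<n}\big(1-c_1\psi(\ell)\nu_k(z)\big)
\]
with $c_1=c_1(\gamma,\lambda)>0$. Under Lebesgue measure on $\Sq$, the $\nu_k$ are independent with mean $\ell/32$. The expected integral is thus at most $\exp(-c_1\psi(\ell)\ell n/32)$. Markov's inequality and the Borel--Cantelli lemma finish the proof.
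\end{proof}

\subsection{The weights}

\begin{lemma}\label{lem:weights}
For each $n\ge0$ there is a Borel function $w_n\ge0$ on $\Sq$, constant on segments of length $\delta_{n+1}$ and determined by the marks, such that the following holds for each segment $I$ of length $\delta_n$.
\begin{itemize}
\item[(i)] The average of $w_n^3\,(9/8)^{\one_{\Omega_n}}$ over $I$ is at most one.
\item[(ii)] Let $G\ge0$ be a function of the subsegments of $I$ whose value on a segment is at most the sum of its values on the two halves. Suppose that $G(J^+)\le2^\ell G(J)/14$ for every marked $J\subset I$ with level in $\J_n$. Then
\[
G(I)\le\sum_{I'\subset I,\ |I'|=\delta_{n+1}}w_n(I')G(I').
\]
\end{itemize}
\end{lemma}

\begin{proof}
In this proof, $\mathbf E$ denotes the average over $z\in I$, and $\mathcal G_i$ is generated by the segments of level $i$. For $j\in\J_n$, let $\chi_j(z)$ be the indicator that $j$ is the first element of $\J_n$ for which $I_j(z)$ is marked. Put $f_j=\mathbf E[\chi_j\mid\mathcal G_{j-\ell}]$. In increasing order of $j\in\J_n$, let $t_j$ be the largest number in $[0,1]$ with $\sum_{i\le j}t_if_i\le1$. It is $\mathcal G_{j-\ell}$-measurable. Define
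\[
\Theta=\sum_jt_jf_j,\qquad Z=\sum_jt_j\chi_j,\qquad w_n=1-\Theta+\frac Z{14}.
\]
The functions $\Theta$ and $Z$ take values in $[0,1]$ and have a common mean $\theta$.

Where $\Theta<1$, all $t_j$ equal one and $Z=\one_{\Omega_n}$. Thus $\one_{\Omega_n}\le\Theta+Z$ and $\mathbf E\one_{\Omega_n}\le2\theta$. Expanding the cube gives $w_n^3\le1-\Theta+Z/2\le2$. Therefore
\[
\mathbf E\big[w_n^3(9/8)^{\one_{\Omega_n}}\big]\le1-\frac\theta2+\frac14\mathbf E\one_{\Omega_n}\le1,
\]
which is (i).

For (ii), note that $X_i(z)=2^iG(I_i(z))$, for $i\ge3\ell n$, is a submartingale. Put $m=3\ell(n+1)$. Stop it at time $j-\ell$ with probability $t_jf_j$, and at time $m$ with the remaining probability $1-\Theta$. This is a randomized stopping time, so
\[
X_{3\ell n}\le\mathbf E[(1-\Theta)X_m]+\sum_j\mathbf E[t_jf_jX_{j-\ell}].
\]
By hypothesis, $X_{j-\ell}\le X_j/14$ where $\chi_j=1$. As $t_j\chi_j$ is $\mathcal G_j$-measurable,
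\[
\mathbf E[t_jf_jX_{j-\ell}]=\mathbf E[t_j\chi_jX_{j-\ell}]\le\tfrac1{14}\mathbf E[t_j\chi_jX_j]\le\tfrac1{14}\mathbf E[t_j\chi_jX_m].
\]
Hence $X_{3\ell n}\le\mathbf E[w_nX_m]$, which is (ii).
\end{proof}

Put $W_0=1$ and $W_n=w_0\cdots w_{n-1}$. Iterating (i) gives $\int_\Sq W_n^3(9/8)^{N_n}\le1$. By H\"older's inequality and Lemma~\ref{lem:marks}, almost surely,
\begin{equation}\label{eq:L2}
\|W_n\|_{L^2(\Sq)}\le\Big(\int_\Sq W_n^3(9/8)^{N_n}\Big)^{1/3}\Big(\int_\Sq(8/9)^{2N_n}\Big)^{1/6}\lesssim\delta_n^{c_*\psi(\ell)},
\end{equation}
with a random constant independent of $n$.

\subsection{Testing a cover}

\begin{proof}[Proof of Proposition~\ref{prop:square}]
Assume \eqref{eq:L2} and the conclusion of Lemma~\ref{lem:merge}. Put $p=2+c_*\psi(\ell)$. Let $\mathcal C$ be a finite cover of $\Sq$ by nonempty relatively open sets. By compactness, it suffices to bound $\sum_{E\in\mathcal C}\diam(E;d)^p$ below by a positive number independent of $\mathcal C$. Implicit constants in this proof may depend on $h$, $d$, $\lambda$ and $\ell$, but not on $\mathcal C$ or $n$.

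\emph{Step 1: merging sets of the same size and location.} Assign to each $E\in\mathcal C$ the integer $n\ge0$ with $6\delta_{n+1}<\diam E\le6\delta_n$, and a point $v\in\delta_{n+1}\Z^2\cap\Sq$ such that $E$ meets $B_{\delta_{n+1}}(v)$. For each pair $(n,v)$ which occurs, let $U_{n,v}$ be the union of the sets assigned to it, and let $E_{n,v}$ be one of these sets with the largest $D_h$-diameter. Then $U_{n,v}\subset B_{7\delta_n}(v)$. Put
\[
\widehat U_{n,v}=\{z\in\Sq:D_h(z,U_{n,v})\le K\diam(U_{n,v};D_h)\}.
\]
Let $\zeta=c_*\psi(\ell)/(4\alpha)$. Lemma~\ref{lem:merge} gives $\diam(\widehat U_{n,v};D_h)\lesssim\delta_n^{-\zeta}\diam(E_{n,v};D_h)$. Apply (b) with $x,y\in E_{n,v}$ at distance at least half of $\diam(E_{n,v};D_h)$. We obtain
\begin{equation}\label{eq:hat}
\diam(\widehat U_{n,v};d)\lesssim\delta_n^{-\alpha\zeta}\diam(E_{n,v};d).
\end{equation}

\emph{Step 2: collapsing the large sets.} For a segment $I$, let $G_n(I)$ be the infimal cost of a finite chain of points of $\Sq$ joining the endpoints of $I$. A step from $x$ to $y$ is free if $x,y\in\widehat U_{m,v}$ for some $(m,v)$ with $m<n$ and $U_{m,v}\cap I\ne\emptyset$. Otherwise it costs $d(x,y)$.

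We check that $G_n$ satisfies the hypotheses of Lemma~\ref{lem:weights}(ii). It is subadditive, since a step which is free for a half of $I$ is free for $I$. Let $J$ be marked, with level $j\in\J_n$ and endpoints $a,b$.
\begin{itemize}
\item Suppose that some $U_{m,v}$ with $m<n$ contains a point $u\in J$. Its Euclidean diameter exceeds $6\delta_n$, so it contains a point $w$ with $|u-w|>3\cdot2^{-j}$. By \eqref{eq:M2}, both endpoints of $J^+$ lie in $\widehat U_{m,v}$. Hence $G_n(J^+)=0$.
\item Otherwise $G_n(J)=d(a,b)$. By \eqref{eq:M1} and (a), each endpoint of $J^+$ is within $d$-distance $2^\ell d(a,b)/28$ of $a$. Hence $G_n(J^+)\le2^\ell G_n(J)/14$.
\end{itemize}
A chain can be shortened so that it uses each set $\widehat U_{m,v}$ for at most one free step. Consequently
\begin{equation}\label{eq:uncollapse}
G_n(I)\le G_{n+1}(I)+\sum_{v:\,U_{n,v}\cap I\ne\emptyset}\diam(\widehat U_{n,v};d).
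\end{equation}

\emph{Step 3: summation.} Fix a horizontal line across $\Sq$, and let $g_n=\sum W_n(I)G_n(I)$, summed over its segments of length $\delta_n$. Then $g_0\ge c_d$, where $c_d>0$ is the $d$-distance between the vertical sides of $\Sq$. For large $n$ we have $g_n=0$, because each segment is connected and is covered by the open sets $U_{m,v}$ which meet it. Lemma~\ref{lem:weights}(ii) and \eqref{eq:uncollapse} give
\[
g_n\le g_{n+1}+\sum_v\diam(\widehat U_{n,v};d)\sum_{|I'|=\delta_{n+1},\ I'\cap U_{n,v}\ne\emptyset}W_{n+1}(I').
\]
The segments in the last sum lie in $B_{8\delta_n}(v)$. Summing over $n$ and integrating over the lines, we find
\[
c_d\le\sum_n\sum_v\diam(\widehat U_{n,v};d)\,\delta_{n+1}^{-1}\int_{\Sq\cap B_{8\delta_n}(v)}W_{n+1}.
\]
For fixed $n$, there are $\lesssim\delta_n^{-2}$ points $v$, and the disks $B_{8\delta_n}(v)$ have overlap bounded in terms of $\ell$. Use \eqref{eq:hat}, then the Cauchy--Schwarz inequality in the integral and in the sum over $v$, and finally H\"older's inequality and \eqref{eq:L2}:
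\begin{align*}
c_d&\lesssim\sum_n\delta_n^{-\alpha\zeta}\Big(\sum_v\diam(E_{n,v};d)^2\Big)^{1/2}\|W_{n+1}\|_{L^2(\Sq)}\\
&\lesssim\Big(\sum_{E\in\mathcal C}\diam(E;d)^p\Big)^{1/p}\sum_{n\ge0}\delta_n^{\,c_*\psi(\ell)-\alpha\zeta-(1-2/p)}.
\end{align*}
Since $1-2/p\le c_*\psi(\ell)/2$, the exponent is at least $c_*\psi(\ell)/4$. The series converges, which gives the required lower bound.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:qc} and \ref{thm:inv}}\label{sec:proof}

We first transfer Proposition~\ref{prop:square} to the sphere, where geodesics make hypothesis (b) automatic.

\begin{proposition}\label{prop:lower}
For each $\tau\in(0,1]$ there is $c_\tau>0$ such that the following holds almost surely. If $H\ge1$ and $f$ is a homeomorphism from a nonempty open set $U\subset\Sph$ onto a metric space with $H_\tau(f)\le H$, then $\dim f(U)\ge2+c_\tau\Psi(H)$.
\end{proposition}

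\begin{proof}
Put $\lambda=2/\tau$. The hypotheses of Proposition~\ref{prop:square} involve only ratios of $D_h$-distances. By translation and scale invariance, that proposition therefore holds almost surely for all admissible $\ell$ and all axis-parallel squares with rational vertices, with the same $c_*$.

Let $d$ be the pullback by $f$ of the metric on $f(U)$. Choose a nonempty open set $U'\subset U$ so small that $D$-geodesics between its points stay in $U$. Choose a rational square in $U'$ on which the comparison of Lemma~\ref{lem:compare} holds. On this square, $\lambda D_h(x,z)\le D_h(x,y)$ implies $D(x,z)\le\tau D(x,y)$. So (a) holds for the least integer $\ell\ge L_2+5$ with $2^\ell\ge28H$. For this $\ell$ we have $\psi(\ell)\asymp\Psi(H)$.

To check (b), let $x,y,z$ be distinct points of the square. Let $P$ be a unit-speed $D$-geodesic from $x$ to $z$, and put $g(r)=d(x,P(r))$. Then $g(r)\le Hd(x,y)$ for $r\le\tau D(x,y)$. Applying the hypothesis at the point $P(r)$ gives $g(r')\le(1+H)g(r)$ for $r\le r'\le(1+\tau)r$. Iterating yields a bound on $d(x,z)/d(x,y)$ which is polynomial in $1\vee(D(x,z)/D(x,y))$. With Lemma~\ref{lem:compare}, this is (b), and Proposition~\ref{prop:square} applies.
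\end{proof}

We work on the almost sure event that Proposition~\ref{prop:upper} holds for all integers $\lambda\ge2$, and Proposition~\ref{prop:lower} for all rational $\tau\in(0,1]$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is Proposition~\ref{prop:lower} with $\tau=1$. Since $H_1(f)\le H_2(f)$, the upper bound for $H\ge C_2$ is Proposition~\ref{prop:upper} with $\lambda=2$. For $1\le H<C_2$, the identity mapping gives $\Delta_\Sph(H)\le d_\gamma$, which suffices after increasing $C$. For the Brownian sphere, $\gamma=\sqrt{8/3}$ and $Q^2/2=25/12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qc}]
Let $d$ be the pullback metric on $U$. For $k\ge1$, let $F_k$ be the set of $x\in U$ such that
\[
d(x,z)\le2Hd(x,y)\quad\text{for all }y,z\in U\text{ with }D(x,z)<D(x,y)<1/k.
\]
Each $F_k$ is closed in $U$, and metric quasiconformality gives $U=\bigcup_kF_k$. By Baire's theorem, some $F_k$ contains a nonempty open set $V$, which we may take to have $D$-diameter less than $1/k$. Then $H_{1/2}(f|_V)\le2H$. Proposition~\ref{prop:lower} gives the result, since $\Psi(2H)\asymp\Psi(H)$.
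\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Let $g\colon\Sph\to Y$ be quasisymmetric. Its inverse is quasisymmetric as well. Choose an integer $\lambda\ge2\vee H_1(g^{-1})$ and a rational $\tau\in(0,1]$ with $H_\tau(g)\le1$. Every quasisymmetric mapping $f$ of $\Sph$ satisfies $H_1(f\circ g^{-1})\le H_\lambda(f)$, so Proposition~\ref{prop:upper} gives $\Delta_Y(H)\le2+C_\lambda\Psi(H)$ for large $H$. Every quasisymmetric mapping $f$ of $Y$ satisfies $H_\tau(f\circ g)\le H_1(f)$, so Proposition~\ref{prop:lower} gives $\Delta_Y(H)\ge2+c_\tau\Psi(H)$.
\end{proof}

\end{document}
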